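\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\area}{\operatorname{area}}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[The dimension of the fast escaping set]{The dimension of the fast escaping set for quasiregular mappings of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fast escaping set of every quasiregular self-map of $\R^d$ of
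transcendental type and finite order has Hausdorff dimension~$d$. This answers
a question of Bergweiler and Rempe on the dimension of the escaping set. It
follows from a lower bound in terms of the growth of the mapping, which is
sharp for $d=2$. We also deduce that the Julia set of a transcendental entire
function of finite order has Hausdorff dimension~$2$, unless the function has a
multiply connected Fatou component.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 2$ and let $f\colon\R^d\to\R^d$ be a quasiregular mapping of
transcendental type; these terms are explained in section~\ref{quasi}. For
$d=2$, such mappings include all transcendental entire functions. We are
concerned with the size of the escaping set
\[
I(f)=\{x\in\R^d\colon f^n(x)\to\infty\},
\]
which was shown to be non-empty by Eremenko~\cite{E} for entire functions and
in~\cite{BFLM} in general. The following subset of $I(f)$ goes back
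to~\cite{BH}, see also~\cite{RS}, and was carried over to higher dimensions by
Bergweiler, Drasin and Fletcher~\cite{BDF}. We write
$M(r,f)=\max_{|x|=r}|f(x)|$ and denote the iterates of $r\mapsto M(r,f)$ by
$M^n(r,f)$.

\begin{definition}
Fix $R>0$ such that $M^n(R,f)\to\infty$. The \emph{fast escaping set} is
\[
A(f)=\{x\in\R^d\colon \exists L\in\N\ \forall n\in\N\colon
|f^{n+L}(x)|\geq M^n(R,f)\}.
\]
\end{definition}

By~\cite{BDF}, this set does not depend on $R$, is non-empty and has only
unbounded components. Hence $\dim I(f)\geq\dim A(f)\geq 1$, where $\dim$ stands
for Hausdorff dimension. Examples with $\dim A(f)=1$ are due to Rempe and
Stallard~\cite{ReS} for $d=2$ and to Bergweiler and Tsantaris~\cite{BT} for
$d=3$. For these examples the \emph{order}
$\limsup_{r\to\infty}\log\log M(r,f)/\log r$ is infinite.

For mappings of finite order, full dimension has been established under various
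additional hypotheses. McMullen~\cite{McM} showed that $\dim I(f)=2$ for
$f(z)=\lambda e^z$. Bara\'nski~\cite{Bar} and Schubert~\cite{Sch} extended this
to the functions of finite order in the Eremenko-Lyubich class $\mathcal B$,
which consists of the transcendental entire functions with a bounded set of
singular values. Outside $\mathcal B$, Bergweiler and Karpi\'nska~\cite{BK}
reached the same conclusion for entire functions satisfying
\[
A\log M(r,f)\leq \log M(Cr,f)\leq B\log M(r,f)
\]
for some $A,B,C>1$ and all large $r$, and Sixsmith~\cite{Six} treated certain
functions of genus zero. For $d=3$, full dimension is known for suitable Zorich
maps~\cite{B1}. In their survey~\cite{BR}, Bergweiler and Rempe ask whether
there is any growth rate at all below which every quasiregular mapping of
transcendental type satisfies $\dim I(f)=d$. Our first theorem says that finite
order is enough.

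\begin{theorem}\label{finiteorder}
If $f\colon\R^d\to\R^d$ is a quasiregular mapping of transcendental type and
finite order, then $\dim A(f)=\dim I(f)=d$.
\end{theorem}

To our knowledge, this is new already for entire functions. It is contained in
the case $q=1$ of the next result.

\begin{theorem}\label{mainthm}
Suppose that $f\colon\R^d\to\R^d$ is quasiregular of transcendental type and
that
\begin{equation}\label{growth}
\limsup_{r\to\infty}\frac{\log\log\log M(r,f)}{\log\log r}\leq q,
\end{equation}
where $1\leq q<\infty$. Then
\[
\dim A(f)\geq 1+\frac{d-1}{q}.
\]
\end{theorem}

For functions in $\mathcal B$, and more generally for functions with a
logarithmic tract, Bergweiler, Karpi\'nska and Stallard~\cite{BKS} proved that
\eqref{growth} implies $\dim I(f)\geq 1+1/q$. As they point out, examples of
Stallard~\cite{St} show that this bound is best possible. Thus
Theorem~\ref{mainthm} is sharp for $d=2$. In particular, \eqref{growth} does
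not force full dimension in the plane for any $q>1$.

\begin{question}
Is the bound in Theorem~\ref{mainthm} also sharp for $d\geq 3$ and $q>1$?
\end{question}

\begin{remark}
Bergweiler and Rempe ask further whether sufficiently slow growth even forces
$I(f)$ to have positive measure. We do not settle this. Finite order is not
sufficient here, since Bergweiler and Cui~\cite{BC} have constructed entire
functions of any positive order whose escaping set has measure zero.
\end{remark}

We turn to the Julia set $J(f)$. Following Bergweiler and Nicks~\cite{BN}, this
is the set of those $x$ for which $\R^d\setminus\bigcup_{n\geq1}f^n(U)$ has
capacity zero whenever $U$ is a neighbourhood of~$x$. All we need from
\cite{BN} is that $J(f)$ is closed, non-empty and completely invariant, and
that it is the usual Julia set if $f$ is an entire function. As in~\cite{NS}, a
domain in $\R^d$ is called \emph{hollow} if its complement has a bounded
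component. In the plane this means that it is multiply connected.

\begin{theorem}\label{juliathm}
Let $f$ and $q$ be as in Theorem~\ref{mainthm}. If no component of
$\R^d\setminus J(f)$ is hollow, then $\dim(A(f)\cap J(f))\geq 1+(d-1)/q$.
\end{theorem}

\begin{corollary}\label{entire}
If $f$ is a transcendental entire function of finite order without multiply
connected Fatou components, then $\dim J(f)=2$.
\end{corollary}

The hypothesis on the Fatou components cannot be dropped, as Bishop~\cite{Bi}
has constructed a transcendental entire function of order zero with
$\dim J(f)=1$.

The usual way to prove such estimates is to pull back by inverse branches of
bounded distortion. These are not at our disposal: we know nothing about the
branching of $f$, and the dilatation of $f^n$ may grow exponentially. We use
instead the central idea of~\cite{BDF}. There a covering theorem for annuli,
obtained from a normal family argument in place of Wiman-Valiron theory, is
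iterated to show that once a set surrounds a large ball, its images surround
balls which grow at essentially the maximal rate. This involves no injectivity
and no loss from the dilatation of the iterates. We accordingly build a Cantor
set from balls whose image under some iterate surrounds a large ball. Energy
estimates for $\log|f^n|$ show that each such ball contains many smaller ones,
with a loss that is only a fixed power of the dilatation of~$f^n$. The growth
of the iterates outweighs this loss. The scheme of nested sets is that
of~\cite{McM}. The use of a large set of radii where the growth is regular, and
the arrangement of pieces along a radial interval, are modelled on~\cite{BKS}.

Section~\ref{prelim} collects the estimates and covering results that we need.
In section~\ref{maxmod} we study the maximum modulus and select the radii to be
used. The main tool is Proposition~\ref{subdiv}, which is proved in
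section~\ref{subdivision} and applied to the iterates of $f$ in
section~\ref{admissible}. Theorems~\ref{mainthm} and~\ref{juliathm} are then
deduced in section~\ref{proofs}.

\section{Preliminaries}\label{prelim}

\subsection{Quasiregular maps}\label{quasi}
We write $B(x,r)$, $\overline B(x,r)$ and $S(x,r)$ for the open ball, closed
ball and sphere with centre $x$ and radius $r$, and $\meas$ for Lebesgue measure
in $\R$ or~$\R^d$.

A continuous map $g\colon\R^d\to\R^d$ of class $W^{1,d}_{\rm loc}$ is
\emph{$K$-quasiregular} if its derivative and its Jacobian determinant satisfy
\[
\frac1K\max_{|h|=1}|g'(x)h|^d\leq J_g(x)\leq K\min_{|h|=1}|g'(x)h|^d
\]
almost everywhere. It is of \emph{transcendental type} if it has no finite or
infinite limit at~$\infty$. The iterate $g^n$ of a $K$-quasiregular map is
$K^n$-quasiregular, and a non-constant quasiregular map is open; see~\cite{Ri}.
For non-constant $g$, the quantity
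\[
H_g(x,r)=\max_{\overline B(x,r)}\log|g|
\]
is therefore continuous and strictly increasing in $r$, and the maximum is
attained on $S(x,r)$.

Let $g$ be non-constant and $K$-quasiregular and put $u=\log|g|$. By a theorem
of Reshetnyak, see \cite[Chapter~14]{HKM}, there is a measurable vector field
$V$ on $\{g\neq0\}$ with
\[
V\cdot\nabla u\geq K^{-1}|\nabla u|^d,\qquad |V|\leq K|\nabla u|^{d-1},
\]
such that $\int V\cdot\nabla\varphi=0$ for all $\varphi\in W^{1,d}$ with
compact support in $\{g\neq 0\}$. Let $\eta\geq0$ be a Lipschitz function with
compact support, and let $\chi\geq 0$ be a non-decreasing function which
vanishes near $-\infty$ and is Lipschitz on
$(-\infty,\max_{\operatorname{supp}\eta}u]$. The choice
$\varphi=\chi(u)\eta^d$ gives
\begin{equation}\label{energy}
\int\chi'(u)|\nabla u|^d\eta^d
\leq dK^2\int\chi(u)|\nabla u|^{d-1}\eta^{d-1}|\nabla\eta|.
\end{equation}
For $v=\max\{u-y,0\}$ with $y\in\R$, this and H\"older's inequality yield the
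Caccioppoli inequality
\begin{equation}\label{cacc}
\int|\nabla v|^d\eta^d\leq (dK^2)^d\int v^d|\nabla\eta|^d .
\end{equation}

The following well-known lemma is obtained by integrating Morrey's inequality
on the spheres $S(x,\rho)$ with respect to~$\rho$.

\begin{lemma}\label{osclemma}
Let $p>d-1$ and let $v$ be a continuous function of class $W^{1,p}$ in
$U=B(x,r_2)\setminus\overline B(x,r_1)$. Then, with $C$ depending only on $d$
and $p$,
\[
\int_{r_1}^{r_2}\Bigl(\osc_{S(x,\rho)}v\Bigr)^p\rho^{d-1-p}\,d\rho
\leq C\int_U|\nabla v|^p .
\]
\end{lemma}

From now on, $f\colon\R^d\to\R^d$ is $K$-quasiregular and of transcendental
type. We abbreviate $H_{f^n}$ to $H_n$, where $f^0$ is the identity, and put
\[
\psi(t)=\log M(e^t,f).
\]
The iterates of $\psi$ satisfy $\psi^p(t)=\log M^p(e^t,f)$ and
\begin{equation}\label{upper}
H_{k+p}(x,r)\leq\psi^p(H_k(x,r)).
\end{equation}
By \cite[Lemma~3.4]{B},
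\begin{equation}\label{liouville}
\lim_{t\to\infty}\psi(t)/t=\infty .
\end{equation}

\subsection{Some covering lemmas}
For a bounded set $U\subset\R^d$, the \emph{topological hull} $T(U)$ is the
complement of the unbounded component of $\R^d\setminus U$.

\begin{theorem}[{\cite[Proposition~2.4 and Theorem~1.4]{BDF}}]\label{bdf}
For all $p\in\N$ and all bounded open sets $U$ we have
$f^p(T(U))\subset T(f^p(U))$. Moreover, there exists $R_1>0$ such that
\[
T(f^p(B(0,R)))\supset\overline B(0,M^p(R/e,f))
\quad\text{for } R>R_1 \text{ and } p\in\N .
\]
\end{theorem}

We will use this in the form of a converse to~\eqref{upper}.

\begin{lemma}\label{persist}
If $e^t>R_1$ and $T(f^k(B(x,r)))\supset B(0,e^{t+1})$, then
$H_{k+p}(x,r)\geq\psi^p(t)$ for all $p\geq0$.
\end{lemma}

\begin{proof}
The case $p=0$ is clear. For $p\geq1$, the first part of Theorem~\ref{bdf}
shows that $T(f^{k+p}(B(x,r)))$ contains $f^p(B(0,e^{t+1}))$. By the second
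part it thus contains $\overline B(0,M^p(e^t,f))$.
\end{proof}

To verify the hypothesis of Lemma~\ref{persist} we use a version of Bohr's
covering theorem. The capacity argument is standard; what matters for us is the
dependence on the dilatation.

\begin{lemma}\label{bohr}
There exists $C_0>0$, depending only on $d$, such that if
$g\colon\R^d\to\R^d$ is non-constant and $L$-quasiregular,
$\log|g(x)|\leq t$ and $H_g(x,r)\geq t+C_0L$, then
\[
T(g(B(x,2r)))\supset B(0,e^t).
\]
\end{lemma}

\begin{proof}
Put $U=g(B(x,2r))$ and $F=g(\overline B(x,r))$. If the conclusion fails, then
every sphere $S(0,\rho)$ with $t<\log\rho<t+C_0L$ meets both
$\R^d\setminus U$ and the continuum~$F$. A function $\varphi\in C_0^\infty(U)$
with $\varphi\geq1$ on $F$ then has oscillation at least $1$ on these spheres,
so that $\int|\nabla\varphi|^d\geq C_0L/C$ by Lemma~\ref{osclemma}. In other
words, the condenser $(U,F)$ has capacity at least $C_0L/C$. By
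\cite[Theorem~II.10.11]{Ri}, this capacity is at most $L$ times that of
$(B(x,2r),\overline B(x,r))$, which depends only on~$d$. For large $C_0$ this
is a contradiction.
\end{proof}

\section{Basic properties of the maximum modulus}\label{maxmod}

If $f$ is an entire function, then $\psi$ is convex. It is shown
in~\cite{BDF} that this fails for quasiregular mappings. However, one
consequence of convexity survives up to a constant factor. It can also be
derived from the estimates for capacitary potentials in \cite[Chapter~6]{HKM},
but we give a direct proof.

\begin{lemma}\label{quasiconvex}
There exists $c\in(0,1)$ such that $\psi(t)-\psi(t-1)\geq c\,\psi(t)/t$ for all
large~$t$.
\end{lemma}

\begin{proof}
In this proof $C$ and $C'$ denote constants depending only on $d$ and $K$, and
$C$ may change from line to line. Let $t>1$ and put
\[
a=\psi(t)-\psi(t-1),\quad b=\psi(t)-\psi(0),\quad u(x)=\log|f(e^tx)|,\quad
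v=\min\{\psi(t)-u,b\}.
\]
Since $b\geq\psi(t)/2$ for large $t$, it suffices to show that $b\leq Cta$.

The function $v$ is continuous and positive in $B(0,1)$ and equals $b$ on
$\overline B(0,e^{-t})$. Its minimum on $S(0,\rho)$ is at most $a$ if
$1/2\leq\rho<1$. We apply \eqref{energy} with $\chi(u)=v^{1-d}-b^{1-d}$ and a
fixed $\eta$ which is supported in $B(0,1)$ and equals $1$ on $B(0,3/4)$.
Together with H\"older's inequality this gives
\begin{equation}\label{logenergy}
\int_{B(0,3/4)}|\nabla\log v|^d\leq C.
\end{equation}
By Lemma~\ref{osclemma} there is a set $Y\subset(1/2,3/4)$ of measure $1/8$
such that the oscillation of $\log v$ on $S(0,\rho)$ is at most $C$ for
$\rho\in Y$. Thus $v(x)\leq C'a$ for $|x|\in Y$. We may assume that
$C'a\leq b/2$, since otherwise we are done.

Now we apply \eqref{energy} with $\chi(u)=b-v$ and
$\eta(x)=8\meas\{\rho\in Y\colon\rho>|x|\}$. Using \eqref{logenergy} we obtain
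\[
\int|\nabla v|^d\eta^d\leq Cb\int_{|x|\in Y}|\nabla v|^{d-1}
\leq Cba^{d-1}\int_{|x|\in Y}|\nabla\log v|^{d-1}\leq Cba^{d-1}.
\]
Choose $\rho\in Y$ such that $\eta\geq1/2$ on $B(0,\rho)$. We have $v=b$ on
$S(0,e^{-t})$ and $v\leq b/2$ on $S(0,\rho)$. The ring between these spheres
has capacity at least $t^{1-d}/C$, and so
$\int|\nabla v|^d\eta^d\geq b^dt^{1-d}/C$. Hence $b\leq Cta$.
\end{proof}

It is convenient to replace $\psi$ by the continuously differentiable function
\[
\beta(t)=\int_{t-1}^t\psi(s)\,ds .
\]
Then $\psi(t-1)\leq\beta(t)\leq\psi(t)$ and $\beta'(t)=\psi(t)-\psi(t-1)$.
Given $D\geq2$, Lemma~\ref{quasiconvex} and \eqref{liouville} show that for all
sufficiently large $t_*$ we have
\begin{equation}\label{beta1}
\beta(t)\geq Dt\quad\text{and}\quad
\beta'(t)\geq\max\{D,c\beta(t)/t\}\qquad\text{for } t\geq t_*-1.
\end{equation}
For $t\geq t_*$ it follows that $\psi(t-2)\leq\beta(t-1)\leq\beta(t)-2$. By
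induction, the iterates satisfy
\begin{equation}\label{beta2}
\psi^p(t-2)+2\leq\beta^p(t)\leq\psi^p(t)\qquad\text{for } t\geq t_*,\ p\geq0.
\end{equation}
The chain rule gives $(\beta^p)'(t)\geq\max\{D^p,c^p\beta^p(t)/t\}$ and hence
\begin{equation}\label{beta3}
\beta^p(t+1)-\beta^p(t)\geq\max\Bigl\{D^p,\frac{c^p\beta^p(t)}{2t}\Bigr\}
\qquad\text{for } t\geq t_*,\ p\geq0.
\end{equation}

We have to stay away from those $t$ near which $\psi$ increases exceptionally
fast, and this must remain possible at all later stages of the construction.
For an open set $E\subset(0,\infty)$, let $E^*$ be the union of all bounded open
intervals $\Delta\subset(0,\infty)$ with $\meas(E\cap\Delta)>\meas(\Delta)/100$,
and let $E^{**}=(E^*)^*$. These sets are open, $E\subset E^*\subset E^{**}$, and
\begin{equation}\label{density}
\meas(E\cap[t,t+h])\leq\frac{h}{100}\qquad
\text{for } t\in(0,\infty)\setminus E^*,\ h>0 .
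\end{equation}

\begin{proposition}\label{heights}
Suppose that \eqref{growth} holds and let $0<\eps<1$. If $t_*$ is sufficiently
large, then there is an open set $E\subset(t_*,\infty)$ such that
$(t_*,\infty)\setminus E$ is unbounded and every $t\in(t_*,\infty)\setminus E$
satisfies:
\begin{enumerate}[(i)]
\item $\psi(t+t^\eps)\leq\beta(t)\exp(t^{q-1+3\eps})$;
\item $\beta(t)\notin E^{**}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\alpha=1-\eps/2$ and $\nu(F)=\int_Ft^{-\alpha}\,dt$, and let
\[
E_0=\{t>t_*\colon \log\psi(t+t^\eps)-\log\psi(t-1)>t^{q-1+3\eps}\}.
\]
By \eqref{growth} we have $\log\psi(t)\leq t^{q+\eps}$ for large $t$. Since
$\psi$ is increasing,
\[
\int_s^{2s}\bigl(\log\psi(t+t^\eps)-\log\psi(t-1)\bigr)\,dt
\leq((2s)^\eps+1)\log\psi(3s)=O(s^{q+2\eps})
\]
as $s\to\infty$. Thus $\meas(E_0\cap[s,2s])=O(s^{1-\eps})$, and so
$\nu(E_0)<\infty$.

Let $F\subset(0,\infty)$ be open. If $\Delta=(a,b)$ is one of the intervals in
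the definition of $F^*$, then
\[
\nu(\Delta)=\frac{b^{1-\alpha}-a^{1-\alpha}}{1-\alpha}
\leq\frac2\eps(b-a)b^{-\alpha}\leq\frac{200}{\eps}\,\nu(F\cap\Delta).
\]
Each compact subset of $F^*$ can be covered by finitely many such intervals
with no point lying in more than two of them. Hence
$\nu(F^*)\leq 400\,\nu(F)/\eps$. Next, \eqref{beta1} gives
\[
\beta(t)^{-\alpha}\beta'(t)\geq c\,(\beta(t)/t)^{1-\alpha}\,t^{-\alpha},
\]
and $\beta(t)/t\to\infty$. So if $t_*$ is large, a change of variable shows
that for all open sets $F$
\[
\nu(\{t>t_*\colon\beta(t)\in F^{**}\})\leq\tfrac12\nu(F).
\]

Define $E_{i+1}=E_0\cup\{t>t_*\colon\beta(t)\in E_i^{**}\}$ for $i\geq0$. By
induction, these open sets increase with $i$ and satisfy
$\nu(E_i)\leq2\nu(E_0)$. Their union $E$ thus has finite $\nu$-measure, so
$(t_*,\infty)\setminus E$ is unbounded. Property (i) holds because
$E_0\subset E$. As the union is increasing, we have $E^*=\bigcup_iE_i^*$ and
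$E^{**}=\bigcup_iE_i^{**}$, and this yields~(ii).
\end{proof}

\section{A subdivision result}\label{subdivision}

The following proposition involves no iteration. It is essential that all
losses in it are bounded by a fixed power of the dilatation, which is why we do
not use Harnack's inequality or distortion theorems in its proof.

\begin{proposition}\label{subdiv}
There exists $C_1\geq1$, depending only on $d$, with the following property.
Let $L\geq2$ and let $g\colon\R^d\to\R^d$ be non-constant and $L$-quasiregular.
Let $E\subset(0,\infty)$ be open, $y\in(0,\infty)\setminus E^{**}$ and
$\ell\geq L^{C_1}$. Suppose that $z\in\R^d$, $w>0$ and $0<\rho'<\rho$ satisfy
$\rho-\rho'\leq Lw$ and $\rho+w\leq128\rho'$, and that
\[
H_g(z,\rho')\leq y+\ell/2,\qquad H_g(z,\rho)=y+\ell,\qquad
H_g(z,\rho+w)\leq y+2\ell .
\]
Then there is a finite collection of at least $L^{-C_1}\ell^d$ balls $B(x,r)$
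such that:
\begin{enumerate}[(i)]
\item the balls $B(x,3r)$ are pairwise disjoint and contained in
$B(z,\rho+w/2)$, and their centres satisfy $|x-z|\geq\rho'$;
\item the radii satisfy $L^{-C_1}w/\ell\leq r\leq L^{C_1}w/\ell$;
\item for each ball there exists $t\in[y,y+2\ell]\setminus E$ with
\[
H_g(x,r/128)\leq t-2,\quad T(g(B(x,r/2)))\supset B(0,e^{t+2}),\quad
H_g(x,r)\leq t+L^{C_1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We write $a\lesssim b$ or $b\gtrsim a$ if $a\leq L^Cb$ with $C$ depending only
on~$d$. Since $L\geq2$, this absorbs factors depending only on~$d$. None of
these exponents will depend on $C_1$, which is chosen last. We may assume that
$z=0$ and $w=1$.

Put $u=\log|g|$ and $v=\max\{u-y,0\}$, and choose $\xi\in S(0,\rho)$ with
$v(\xi)=\ell$. Let
\[
Q=\{x\colon\rho'\leq|x|\leq\rho+\tfrac14,\ |x-\xi|\leq L+1\}
\]
and let $Q'$ be the open $\frac14$-neighbourhood of $Q$. We have $v\leq2\ell$
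in the $\frac12$-neighbourhood of~$Q$. Taking a cut-off function $\eta$ which
vanishes outside the latter set, with $\eta=1$ on $Q'$ and $|\nabla\eta|\leq4$,
we deduce from \eqref{cacc} that
\begin{equation}\label{vbound}
\int_{Q'}|\nabla v|^d\lesssim\ell^d .
\end{equation}

\emph{Step 1: the set $P=\{x\in B(\xi,\frac14)\colon v(x)>0.9\ell\}$ satisfies
$\meas P\gtrsim1$.} This is clear if $S(\xi,\sigma)\subset P$ for a set of
$\sigma\in(\frac18,\frac14)$ of measure at least $\frac1{16}$. Otherwise note
that $\max_{S(\xi,\sigma)}v\geq\ell$ by the maximum principle. So
$\max\{v,0.9\ell\}$ has oscillation at least $0.1\ell$ on $S(\xi,\sigma)$ for a
set of $\sigma\in(\frac18,\frac14)$ of measure at least~$\frac1{16}$.
Lemma~\ref{osclemma} with $p=d-\frac12$, H\"older's inequality and
\eqref{vbound} now give
\[
\ell^p\lesssim\int_P|\nabla v|^p\lesssim(\meas P)^{1-p/d}\ell^p,
\]
as required.

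\emph{Step 2: points near which $u$ increases.} For $0<W\leq0.1\ell$ put
$\sigma_0=20LW/\ell$ and consider the compact set
\[
F=\{x\in Q\colon u(x)\geq y+\ell/2,\ u(x)\notin E^*,\
H_g(x,\sigma_0)\geq u(x)+W\}.
\]
We claim that $\meas F\geq2\delta$, where $\delta\gtrsim1$ does not depend
on~$W$.

The set $P$ does not meet $\overline B(0,\rho')$. Let
$\Omega=\{x/|x|\colon x\in P\}$. Since
$\meas P\leq(\rho+1)^{d-1}\area\Omega$ and $\rho+1\leq128\rho'$, Step~1 gives
\begin{equation}\label{directions}
(\rho')^{d-1}\area\Omega\gtrsim1 .
\end{equation}
Fix $\omega\in\Omega$ and let
$\gamma_\omega=\{s\omega\colon\rho'\leq s\leq\rho+\frac14\}$. This segment
meets $P$ and has length at most $L+\frac14$, so it lies in $Q$. At its initial
point we have $v\leq\ell/2$. For $0.5\ell\leq h\leq0.9\ell$ let $\tau(h)$ be the
smallest $s\geq\rho'$ with $v(s\omega)=h$. Then $\tau$ is increasing and takes
values in an interval of length less than $2L$. Therefore
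\[
\int_{0.5\ell}^{0.8\ell}\bigl(\tau(h+W)-\tau(h)\bigr)\,dh\leq2LW,
\]
and the set of $h\in[0.5\ell,0.8\ell]$ with $\tau(h+W)-\tau(h)>\sigma_0$ has
measure at most $0.1\ell$. As $y\notin E^{**}$, the set of $h\in[0,\ell]$ with
$y+h\in E^*$ has measure at most $0.01\ell$, by \eqref{density} applied
to~$E^*$. For all remaining $h\in[0.5\ell,0.8\ell]$ we have
$\tau(h)\omega\in F$. Hence $\meas v(F\cap\gamma_\omega)\geq0.1\ell$.

For almost all $\omega\in\Omega$ the function $v$ is absolutely continuous on
$\gamma_\omega$, and we obtain
$\int_{F\cap\gamma_\omega}|\nabla v|\,ds\geq0.1\ell$. We integrate over
$\Omega$ and use \eqref{directions}, H\"older's inequality and \eqref{vbound}
to find that
\[
\ell\lesssim\int_F|\nabla v|\lesssim(\meas F)^{1-1/d}\ell .
\]
This proves the claim.

\emph{Step 3: points near which $u$ does not increase too fast.} By
\eqref{vbound} and the weak type inequality for the Hardy-Littlewood maximal
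function, there exist $\lambda\lesssim\ell$ and a set $F_0\subset Q$ with
$\meas F_0\leq\delta$, both independent of $W$, such that
\[
\int_{B(x,\sigma)}|\nabla v|^d\leq(\lambda\sigma)^d\qquad
\text{for } x\in Q\setminus F_0,\ 0<\sigma\leq\tfrac14 .
\]
Let $x\in Q\setminus F_0$ and $0<\sigma\leq\frac18$. Summing Poincar\'e's
inequality over the balls $B(x,2^{1-i}\sigma)$, $i\geq0$, we see that the mean
of $|v-v(x)|$ over $B(x,2\sigma)$ is $\lesssim\lambda\sigma$. Together with
Lemma~\ref{osclemma} for $p=d$, this shows that there is a sphere
$S(x,\sigma')$ with $\sigma<\sigma'<2\sigma$ on which both the mean of
$|v-v(x)|$ and the oscillation of $v$ are $\lesssim\lambda\sigma$. By the
maximum principle, $v-v(x)\lesssim\lambda\sigma$ in $\overline B(x,\sigma)$.

Put $Z=F\setminus F_0$ and $\phi_x(\sigma)=H_g(x,\sigma)-u(x)$. Then
$\meas Z\geq\delta$. Since $v(x)=u(x)-y$ on $F$ and $\ell=20LW/\sigma_0$, we
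have shown that there exists $\Lambda$, independent of $W$, with
$1\leq\Lambda\lesssim1$ and
\begin{equation}\label{twosided}
\phi_x(\sigma_0)\geq W\quad\text{and}\quad
\phi_x(\sigma)\leq\Lambda W\frac{\sigma}{\sigma_0}\qquad
\text{for } x\in Z,\ 0<\sigma\leq\tfrac18 .
\end{equation}

\emph{Step 4: choice of the balls.} We now fix $W=10\Lambda(2+C_0L)$, with
$C_0$ from Lemma~\ref{bohr}. Then $1\leq W\lesssim1$. If $C_1$ is large, the
hypothesis $\ell\geq L^{C_1}$ ensures that $W\leq0.1\ell$ and
$\sigma_0\leq1/48$.

Let $x\in Z$. By \eqref{twosided}, the function $\phi_x(\sigma)/\sqrt\sigma$
tends to $0$ as $\sigma\to0$. Let $\sigma$ be a point where it attains its
maximum on $(0,\sigma_0]$, and put $h=\phi_x(\sigma)$. Then
\[
W\sqrt{\sigma/\sigma_0}\leq h\leq\Lambda W\sigma/\sigma_0
\quad\text{and}\quad\phi_x(\sigma/4)\leq h/2 .
\]
It follows that $\sigma\geq\sigma_0/\Lambda^2$ and
$h\geq W/\Lambda=10(2+C_0L)$. Since $u(x)\notin E^*$, we can use
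\eqref{density} to choose
\[
t\in[u(x)+0.6h,\,u(x)+0.7h]\setminus E .
\]
Then $y\leq t\leq H_g(x,\sigma)\leq y+2\ell$. Put $r=4\sigma$. We have
\[
H_g(x,r/128)\leq H_g(x,\sigma/4)\leq u(x)+h/2\leq t-2 .
\]
Moreover, $u(x)\leq t+2$ and $H_g(x,\sigma)\geq t+2+C_0L$, so
Lemma~\ref{bohr} shows that $T(g(B(x,r/2)))$ contains $B(0,e^{t+2})$. Finally,
$H_g(x,r)-t\leq\phi_x(4\sigma_0)\leq4\Lambda W\lesssim1$. Thus $B(x,r)$
satisfies (iii) if $C_1$ is large. It also satisfies (ii), since
$4\sigma_0/\Lambda^2\leq r\leq4\sigma_0$.

We let $x$ run through a maximal subset of $Z$ whose points have mutual
distance at least $24\sigma_0$. Then (i) holds, because
$3r\leq12\sigma_0\leq\frac14$ and $Z\subset Q$. By maximality the balls
$B(x,24\sigma_0)$ cover $Z$, so their number is
$\gtrsim\delta\sigma_0^{-d}\gtrsim\ell^d$.
\end{proof}

\section{Admissible balls}\label{admissible}

Suppose that \eqref{growth} holds and fix $0<\eps\leq1/6$. With $c$ from
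Lemma~\ref{quasiconvex} and $C_1$ from Proposition~\ref{subdiv}, we put
\[
\kappa=1+\frac{2d+2}{\eps},\qquad
\Gamma=\max\Bigl\{(16K^2)^{C_1},\ \frac{16K^2}{\eps},\ \frac2c,\
\sup_{j\geq1}\frac{j^{2d}}{2^{\eps(j-1)}}\Bigr\},\qquad
D=\Gamma^{\kappa/\eps}.
\]
We then choose $t_*>\log R_1$ so large that \eqref{beta1}--\eqref{beta3} and
Proposition~\ref{heights} apply and that
\begin{equation}\label{tstar}
1+\frac{2\log t+t^{q-1+4q\eps}}{\log2}\leq t^{q-1+5q\eps}
\qquad\text{for } t>t_* .
\end{equation}
Let $E$ be the set given by Proposition~\ref{heights}.

\begin{definition}
Let $k\geq0$ be an integer and let $t\in(t_*,\infty)\setminus E$ with
$t\geq D^{k+1}$. A ball $B(z,r)$ is \emph{admissible}, with \emph{level} $k$
and \emph{height} $t$, if
\begin{gather}
H_k(z,r/128)\leq t-2,\label{A1}\\
T(f^k(B(z,r/2)))\supset B(0,e^{t+2}),\label{A2}\\
H_k(z,r)\leq t+\Gamma^{k+1}.\label{A3}
\end{gather}
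\end{definition}

For a ball $B=B(z,r)$ we write $3B=B(z,3r)$.

\begin{proposition}\label{step}
Let $B=B(z,r)$ be admissible with level $k$ and height $t$. Then there exist
$n>k$, a finite collection $\mathcal C(B)$ of admissible balls of level $n$,
and positive weights $m(B')$, $B'\in\mathcal C(B)$, with sum $1$, such that:
\begin{enumerate}[(i)]
\item the balls $3B'$ are pairwise disjoint and contained in $B$;
\item if $B'$ has radius $\theta r$ and height $t'$, then
\[
m(B')\leq\theta^{d-\eps}\quad\text{and}\quad
\beta^{n-k}(t)\leq t'\leq\theta^{-1-\eps}t;
\]
\item if $U$ is a ball of radius $\delta$ and $1\leq s\leq d$, then
\[
\sum_{B'\subset U}m(B')\leq t^{(q-1)(s-1)+7dq\eps}
\Bigl(\frac{\delta}{r}\Bigr)^{s}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L=(16K^2)^{k+1}$ and $G=\Gamma^{k+1}$. By the choice of the constants,
\[
L\geq16(k+1),\qquad G\geq\max\{L^{C_1},L/\eps,2c^{-k-1}\},\qquad
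G^\kappa\leq t^\eps .
\]

\emph{Step 1: choice of the level.} For $0\leq p\leq k+1$ let
\[
\sigma_p=r-\frac{pr}{2(k+1)},\qquad y_p=\beta^p(t),\qquad
h_p=H_{k+p}(z,\sigma_p)-y_p .
\]
Since $\sigma_p\geq r/2$, it follows from \eqref{A2}, Lemma~\ref{persist} and
\eqref{beta2} that
\[
H_{k+p}(z,\sigma_p)\geq\psi^p(t+1)\geq\beta^p(t+1).
\]
Hence, by \eqref{beta3},
\begin{equation}\label{hp}
h_p\geq D^p\quad\text{and}\quad y_p\leq Gth_p .
\end{equation}
In particular $h_{k+1}\geq G^\kappa$, whereas $h_0\leq G<G^\kappa$
by~\eqref{A3}. From now on let $p$ be the smallest index with
$h_p\geq G^\kappa$, and put $n=k+p$ and $y=y_p$. Then $k<n\leq2k+1$, so $f^n$
is $L$-quasiregular. Repeated application of Proposition~\ref{heights}~(ii)
gives $y_{p-1}\notin E$ and $y\notin E^{**}$.

By the minimality of $p$ we have $h_{p-1}<G^\kappa\leq t^\eps\leq y_{p-1}^\eps$,
and so $y_{p-1}\leq t^{1+2\eps}$ by~\eqref{hp}. Now \eqref{upper} and
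Proposition~\ref{heights}~(i) yield
\[
H_n(z,\sigma_{p-1})\leq\psi(y_{p-1}+y_{p-1}^\eps)
\leq y\exp\bigl(y_{p-1}^{q-1+3\eps}\bigr).
\]
As $y\leq t^2h_p$ and $(1+2\eps)(q-1+3\eps)\leq q-1+4q\eps$, we conclude that
\begin{equation}\label{top}
H_n(z,\sigma_{p-1})\leq h_p\,t^2\exp\bigl(t^{q-1+4q\eps}\bigr).
\end{equation}

\emph{Step 2: division into shells.} By \eqref{A1}, \eqref{upper} and
\eqref{beta2} we have $H_n(z,r/128)\leq y$. So for $j\geq0$ we can define
$\ell_j$ and $\rho_j>r/128$ by
\[
\ell_j=2^{j-1}h_p,\qquad H_n(z,\rho_j)=y+\ell_j .
\]
Then $\rho_1=\sigma_p$. Let $N\geq1$ be the largest index with
$\rho_N<\sigma_{p-1}$. By \eqref{top} and \eqref{tstar},
\begin{equation}\label{Nbound}
N\leq t^{q-1+5q\eps}.
\end{equation}
We decrease $\rho_{N+1}$, if necessary, so that $\rho_{N+1}=\sigma_{p-1}$, and
put $w_j=\rho_{j+1}-\rho_j$ for $0\leq j\leq N$. Then
\[
\sum_{j=0}^Nw_j\leq r\quad\text{and}\quad
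\sum_{j=1}^Nw_j=\frac{r}{2(k+1)}\geq\frac{8r}{L}.
\]
For $1\leq j\leq N$ consider the conditions
\begin{equation}\label{goodj}
w_j\geq\frac{w_{j-1}}{L}\quad\text{and}\quad w_j\geq\frac{r}{Gj^{1+\eps}}.
\end{equation}
The $w_j$ which violate the first condition have sum at most $r/L$. Those which
violate the second have sum at most $2r/(\eps G)\leq2r/L$. Hence there is a set
$\Sigma\subset\{1,\dots,N\}$ of indices, all of the same parity and all
satisfying \eqref{goodj}, such that
\[
w_\Sigma=\sum_{j\in\Sigma}w_j\geq\frac rG .
\]

\emph{Step 3: the balls and their weights.} For $j\in\Sigma$, the hypotheses of
Proposition~\ref{subdiv} hold with $g=f^n$, $\ell=\ell_j$, $\rho'=\rho_{j-1}$,
$\rho=\rho_j$ and $w=w_j$. Let $\mathcal C_j$ be the resulting collection of
balls and let $\mathcal C(B)=\bigcup_{j\in\Sigma}\mathcal C_j$. Since
$L^{C_1}\leq\Gamma^{n+1}$ and $y\geq D^pt\geq D^{n+1}$, each
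$B'\in\mathcal C_j$ is admissible with level $n$ and some height
$t'\in[y,y+2\ell_j]$. We give it the weight
\[
m(B')=\frac{w_j}{w_\Sigma\cdot\#\mathcal C_j}.
\]
Let $\theta r$ be the radius of $B'$. We have $\#\mathcal C_j\geq\ell_j^d/G$
and $w_j/(G\ell_j)\leq\theta r\leq Gw_j/\ell_j$. Thus
\begin{equation}\label{weight}
m(B')\leq G^{d+2}\,\frac{w_j}{r}\Bigl(\frac{\theta r}{w_j}\Bigr)^d .
\end{equation}
Also, $1/\theta\geq\ell_j/G\geq2^{j-1}G^{\kappa-1}$, and so by the choice of
$\kappa$ and $\Gamma$,
\begin{equation}\label{gain}
\theta^{-\eps}\geq2^{\eps(j-1)}G^{2d+2}\geq j^{2d}G^{2d+1}.
\end{equation}
It follows from \eqref{hp}, \eqref{goodj}, \eqref{weight} and \eqref{gain} that
\[
m(B')\leq G^{2d+1}j^{2d}\theta^d\leq\theta^{d-\eps}
\quad\text{and}\quad
t'\leq Gth_p+2\ell_j\leq2Gt\ell_j\leq\frac{2G^2t}{\theta}\leq\theta^{-1-\eps}t .
\]
This proves (ii).

In view of Proposition~\ref{subdiv}~(i), to prove (i) we only need to separate
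balls belonging to different indices $i<j$ in $\Sigma$. If
$B''\in\mathcal C_i$, then $3B''\subset B(z,\rho_i+w_i/2)$. If
$B'\in\mathcal C_j$, then its centre has distance at least
$\rho_{j-1}\geq\rho_i+w_i$ from $z$, and by \eqref{gain} and \eqref{goodj} the
radius of $3B'$ is at most $r/(2Gj^2)\leq w_i/2$. Hence
$3B'\cap3B''=\emptyset$.

\emph{Step 4: proof of (iii).} Let $\Sigma'$ be the set of $j\in\Sigma$ for
which $U$ contains a ball of $\mathcal C_j$. The total weight of
$\mathcal C_j$ is at most $Gw_j/r$. Using this if $w_j\leq\delta$, and
\eqref{weight} with a comparison of volumes if $w_j>\delta$, we see that the
balls of $\mathcal C_j$ contained in $U$ have total weight at most
\[
G^{d+2}\,\frac{w_j}{r}\min\Bigl\{1,\frac{\delta}{w_j}\Bigr\}^{d}
\leq G^{d+2}\,\frac{\min\{w_j,\delta\}}{r}
\Bigl(\frac{\delta}{w_j}\Bigr)^{s-1}.
\]
The intervals $[\rho_{j-1},\rho_{j+1}]$, $j\in\Sigma'$, have disjoint
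interiors. They all meet the interval $\{|x-z|\colon x\in U\}$, whose length is
at most $2\delta$, and at most two of them are not contained in it. Therefore
$\sum_{j\in\Sigma'}\min\{w_j,\delta\}\leq4\delta$. As
$w_j\geq r/(GN^{1+\eps})$, we obtain
\[
\sum_{B'\subset U}m(B')\leq4G^{2d+1}N^{(1+\eps)(s-1)}
\Bigl(\frac\delta r\Bigr)^s .
\]
Here $4G^{2d+1}\leq G^\kappa\leq t^\eps$, and $N^{1+\eps}\leq t^{q-1+7q\eps}$
by~\eqref{Nbound}. This gives (iii).
\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{juliathm}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $1<s<1+(d-1)/q$, so that $d-s>(q-1)(s-1)$. Choose $\eps\in(0,1/6]$ so small
that $\tau=(q-1)(s-1)+7dq\eps$ satisfies
\begin{equation}\label{exponent}
d-\eps-s-(1+\eps)\tau\geq0 .
\end{equation}
We use the notation of section~\ref{admissible} for this $\eps$.

Take $t_0\in(t_*,\infty)\setminus E$ with $t_0\geq D$, and so large that
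$R=e^{t_0-2}$ satisfies $M^n(R,f)\to\infty$. Put $r_0=2e^{t_0+2}$. As
$\log64>4$, the ball $B_0=B(0,r_0)$ is admissible with level $0$ and
height~$t_0$. Using Proposition~\ref{step}, we define
\[
\mathcal G_0=\{B_0\},\qquad
\mathcal G_{i+1}=\bigcup_{B\in\mathcal G_i}\mathcal C(B),\qquad
X=\bigcap_{i\geq0}\bigcup_{B\in\mathcal G_i}\overline B .
\]
For each $i$, the balls $3B$ with $B\in\mathcal G_i$ are pairwise disjoint, and
the radii in $\mathcal G_i$ are at most $3^{-i}r_0$. The set $X$ is compact and
carries a probability measure $\mu$ such that $\mu(B')=m(B')\mu(B)$ for
$B\in\mathcal G_i$ and $B'\in\mathcal C(B)$.

Fix $x\in X$. Let $B_i$ be the ball of $\mathcal G_i$ containing $x$, and let
$r_i$, $k_i$ and $t_i$ be its radius, level and height. Then $k_i\geq i$, and
Proposition~\ref{step}~(ii) gives by induction
\begin{equation}\label{chain}
\mu(B_i)\leq\Bigl(\frac{r_i}{r_0}\Bigr)^{d-\eps}\quad\text{and}\quad
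\beta^{k_i}(t_0)\leq t_i\leq t_0\Bigl(\frac{r_0}{r_i}\Bigr)^{1+\eps}.
\end{equation}

We first check that $x\in A(f)$. By \eqref{A2}, \eqref{chain} and
\eqref{beta2}, there exists $x_i\in B_i$ with
$|f^{k_i}(x_i)|\geq e^{t_i}\geq M^{k_i}(R,f)$. For $n\leq k_i$ we also have
$|f^{k_i}(x_i)|\leq M^{k_i-n}(|f^n(x_i)|,f)$. Since the maximum modulus is
strictly increasing, it follows that $|f^n(x_i)|\geq M^n(R,f)$. Letting
$i\to\infty$, we obtain $|f^n(x)|\geq M^n(R,f)$ for all $n$. Thus
$X\subset A(f)$.

Now let $0<\delta<r_0$ and choose $i$ with $r_{i+1}\leq\delta<r_i$. Then
$B(x,\delta)\subset3B_i$, so $X\cap B(x,\delta)$ is covered by those
$B'\in\mathcal C(B_i)$ which meet $B(x,\delta)$. Each such $B'$ has radius at
most $\delta$, because either $B'=B_{i+1}$ or $x\notin3B'$. It is therefore
contained in $B(x,3\delta)$. Proposition~\ref{step}~(iii), \eqref{chain} and
\eqref{exponent} yield
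\[
\mu(B(x,\delta))\leq\mu(B_i)\,t_i^\tau\Bigl(\frac{3\delta}{r_i}\Bigr)^s
\leq t_0^\tau\Bigl(\frac{r_i}{r_0}\Bigr)^{d-\eps-s-(1+\eps)\tau}
\Bigl(\frac{3\delta}{r_0}\Bigr)^s
\leq t_0^\tau\Bigl(\frac{3\delta}{r_0}\Bigr)^s .
\]
By the mass distribution principle \cite[Proposition~4.9]{Fa} we have
$\dim X\geq s$. The theorem follows on letting $s\to1+(d-1)/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{juliathm}]
It suffices to show that the set $X$ constructed above lies in $J(f)$. Suppose
that $x\in X\setminus J(f)$ and fix a point $a\in J(f)$. For large $i$, the
ball $B_i$ does not meet $J(f)$ and $|a|<e^{t_i}$. By complete invariance, the
bounded domain $U_i=f^{k_i}(B_i)$ is contained in a component $U$ of
$\R^d\setminus J(f)$. By \eqref{A2} we have $a\in T(U_i)$, so $a$ lies in a
bounded component of $\R^d\setminus U_i$. This set contains the component of
$\R^d\setminus U$ to which $a$ belongs. Hence $U$ is hollow, contrary to the
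hypothesis.
\end{proof}

\end{document}
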